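# The Davenport–Heilbronn theorems with error terms $X^{7/11+\varepsilon}$ and $X^{71/109+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the error term in the two-term asymptotic formula for the number of cubic fields is $O(X^{7/11+\varepsilon})$. This is smaller than the best bound previously known under the Generalized Riemann Hypothesis. For 3-torsion in class groups of quadratic fields we obtain $O(X^{71/109+\varepsilon})$, the first exponent below $2/3$. The main new tool is a large sieve inequality for sparse families of cubic fields. We apply it on both sides of the functional equation of twisted Shintani zeta functions.

## 1. Introduction

Let $N^\pm(X)$ be the number of isomorphism classes of cubic fields $K$ with discriminant $0<\pm D_K\le X$. Put $C^+=1$, $C^-=3$ and
$$c_1^\pm=\frac{C^\pm}{12\zeta(3)},\qquad c_2^\pm=\sqrt{C^\pm}\,\frac{4\zeta(1/3)}{5\Gamma(2/3)^3\zeta(5/3)}.$$
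Davenport and Heilbronn [DH] proved that $N^\pm(X)\sim c_1^\pm X$, and Belabas, Bhargava and Pomerance [BBP] obtained a power saving. A secondary term was conjectured by Datskovsky–Wright and by Roberts. The formula
$$N^\pm(X)=c_1^\pm X+c_2^\pm X^{5/6}+O_\varepsilon(X^{\theta+\varepsilon})\tag{1.1}$$
is known with the following exponents.

| Source | $\theta$ |
|---|---|
| Bhargava–Shankar–Tsimerman [BST] | $13/16$ |
| Taniguchi–Thorne [TT1] | $7/9$ |
| Bhargava–Taniguchi–Thorne [BTT] | $2/3$ |
| Ahlquist [Ah], using Cureton and Thorner's zero-free half-plane for Dedekind zeta functions | $2/3-1/591=0.6649\ldots$ |
| Ahlquist [Ah], assuming GRH | $2/3-1/51=0.6470\ldots$ |

All of our results are unconditional and use no information about zeros of $L$-functions.

**Theorem 1.1.** *Formula (1.1) holds with $\theta=7/11=2/3-1/33=0.6363\ldots$.*

For 3-torsion in class groups, the exponent $18/23$ of [TT1] was lowered to $2/3$ in [BTT]. Improving on $2/3$ is left open in [Ah].

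**Theorem 1.2.** *With $D$ running over fundamental discriminants,*
$$\sum_{0<\pm D\le X}\#\mathrm{Cl}(\mathbb Q(\sqrt D))[3]=\frac{3+C^\pm}{\pi^2}X+\sqrt{C^\pm}\,\frac{8\zeta(1/3)}{5\Gamma(2/3)^3}\prod_p\Big(1-\frac{p^{1/3}+1}{p(p+1)}\Big)X^{5/6}+O_\varepsilon(X^{71/109+\varepsilon}).$$

Here $71/109=0.6513\ldots$.

For smoothed counts of cubic fields, Shankar, Södergren and Templier [SST] obtained the exponent $2/3$. The results of [Ah] give $2/3-1/591$ unconditionally and $1/2$ under GRH. We improve the unconditional exponent to $29/48=0.6041\ldots$.

**Theorem 1.3.** *If $\psi\in C_c^\infty(0,\infty)$ has Mellin transform $\tilde\psi$, then, summing over cubic fields,*
$$\sum_{\pm D_K>0}\psi(|D_K|/X)=c_1^\pm\tilde\psi(1)X+\tfrac56c_2^\pm\tilde\psi(\tfrac56)X^{5/6}+O_{\psi,\varepsilon}(X^{29/48+\varepsilon}).$$

Write $\zeta_K(s)/\zeta(s)=L(s,\rho_K)=\sum\lambda_K(n)n^{-s}$. Thus $\lambda_K(p)=2,0,-1,1,0$ for the splitting types $(111),(12),(3),(1^21),(1^3)$. Let $C(K,K')$ be the Artin conductor of $\rho_K\otimes\rho_{K'}$. The symbol $\sum^\flat$ denotes a sum over squarefree integers.

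**Theorem 1.4.** *Let $1\le R\le Z$. Let $\mathcal F$ be a set of at most $R$ non-isomorphic cubic fields with $C(K,K')\le Z^4$ for all $K,K'\in\mathcal F$. For every integer $k\ge1$, every $Q\geq 1$ and all complex numbers $a_q$,*
$$\sum_{K\in\mathcal F}\Big|\sum_{q\le Q}^{\flat}a_q\lambda_K(q)\Big|^{2k}\ll_{k,\varepsilon}(QZ)^\varepsilon\big(Q^k+Q^{k/2}R^{1/4}Z\big)\|a\|_2^{2k}.$$

The diagonal term $Q^k$ dominates once $Q^k\ge R^{1/2}Z^2$. The general large sieve of Pascadi and Thorner [PT], which refines that of Duke and Kowalski [DK], requires $Q^k\ge RZ^2$.

### Method and credits

The discriminant-reducing identity of [BST] expresses the count of fields through Shintani zeta functions twisted by $\lambda_K(q)$. Ahlquist [Ah] made this observation and exploited cancellation in $q$. For the smoothed count under GRH, he also used the fact that Artin coefficients reappear after the functional equation. We prove an exact self-dual functional equation by O'Dorney's method of Poisson summation in Galois cohomology [OD].

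At height $T$, Gallagher's lemma reduces the problem to fields whose discriminants lie in an interval of relative length $1/T$. We apply Theorem 1.4 to these families, on whichever side of the functional equation is shorter.

The proof of Theorem 1.4 uses the positivity of Rankin–Selberg coefficients as in [LP, PT]. It also uses a recursion modelled on Heath-Brown's quadratic large sieve [HB], and a lengthening of the sum by squares of primes similar to a device of Li [Li].

### Notation

We write $s=\sigma+it$, and $n\sim N$ means $N\le n<2N$. The functions $\tau$ and $\tau_k$ are divisor functions, and $\omega(n)$ counts prime factors. We write $A\lessapprox B$ if $A\ll_\varepsilon\mathcal X^\varepsilon B$ for all $\varepsilon>0$, where the size parameter $\mathcal X$ is specified in context. Losses of $\mathcal X^{O(\varepsilon)}$ from lines such as $\sigma=1+\varepsilon$ are absorbed in this notation.

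## 2. The large sieve

In proving Theorem 1.4 we may assume that all $K\in\mathcal F$ have the same signature. Since $\rho_K\otimes\rho_K$ contains $\rho_K$, every prime dividing $D_K$ divides $C(K,K)$. Hence $c^{\omega(D_K)}\ll Z^\varepsilon$ for each fixed $c$. In this section $\mathcal X=NZ$.

### 2.1. Positivity

Matrices are indexed by $\mathcal F\times\mathcal F$. We write $\|\cdot\|$ for the operator norm, $\circ$ for the entrywise product, and $\preceq$ for the positive semidefinite order. We use two standard facts.

* **(S1)** If $0\preceq G\preceq G'$ and $0\preceq H\preceq H'$, then $0\preceq G\circ H\preceq G'\circ H'$. This follows from Schur's product theorem.
* **(S2)** Suppose $H(K,K')=\sum_i\alpha_i(K)\beta_i(K')$, where $\sum_i|\alpha_i(K)|^2\le h$ and $\sum_i|\beta_i(K')|^2\le h$ for all $K,K'$. Then $\|H\circ G\|\le h\|G\|$ for every $G$, by Cauchy–Schwarz. In particular this applies when $H\succeq0$ has diagonal entries at most $h$.

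Define real symmetric matrices $A_n$ by
$$L(s,\rho_K\otimes\rho_{K'})=\sum_nA_n(K,K')n^{-s}.$$
Then $|A_n(K,K')|\le\tau_4(n)$, and $A_{mn}=A_m\circ A_n$ when $(m,n)=1$.

Fix a prime $p$ with inertia group $I_p$ and a Frobenius element $\mathrm{Fr}$. Let $\chi_K$ be the character of $\rho_K$, which is real. Using Haar probability measure on $I_p$, put
$$v_j(K)=\int_{I_p}\chi_K(\mathrm{Fr}^j\iota)\,d\iota,\qquad P_j(K,K')=\int_{I_p}\chi_K(\mathrm{Fr}^j\iota)\chi_{K'}(\mathrm{Fr}^j\iota)\,d\iota .$$
Then $v_1(K)=\lambda_K(p)$, and $0\preceq v_jv_j^{\mathsf T}\preceq P_j$ by Cauchy–Schwarz. Entrywise, we have
$$\sum_{j\ge0}A_{p^j}z^j=\exp\Big(\sum_{j\ge1}P_jz^j/j\Big).$$
By (S1), $A_n\succeq0$ for all $n$, and
$$\big(\lambda_K(q)\lambda_{K'}(q)\big)_{K,K'}\preceq A_q\qquad(q\text{ squarefree}).\tag{2.1}$$

Put $G(N)=\sum_{n\le N}A_n$ and $\Delta(N)=\|G(N)\|$. The function $\Delta$ is nondecreasing. By positivity and Cauchy–Schwarz,
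$$\Big\|\sum_{n\le N}z_nA_n\Big\|\le\Delta(N)\qquad\text{whenever }|z_n|\le1.\tag{2.2}$$
Call a pair $(\alpha,\beta)$ *admissible* if $\Delta(N)\lessapprox\alpha N+\beta N^{1/2}$ for all $N\ge1$. Only pairs with $\alpha,\beta\ll Z^2$ will occur. Bounding $\Delta(N)$ by the trace shows that $(R,0)$ is admissible.

### 2.2. Four lemmas

**Lemma 2.1.** *If $(1,\beta)$ is admissible, then $\|G(N)^{\circ k}\|\lessapprox N^k+\beta N^{k/2}$ for each fixed $k$. Moreover $(R^{1/2},R^{1/2}\beta^{1/2})$ is admissible.*

*Proof.* Write $n_1\cdots n_k=w\ell$ with $w$ powerful, $\ell$ squarefree and $(w,\ell)=1$. Put $w_i=(n_i,w)$. Then
$$A_{n_1}\circ\dots\circ A_{n_k}=A_{w_1}\circ\dots\circ A_{w_k}\circ A_\ell,$$
and therefore
$$G(N)^{\circ k}\preceq\sum_{\substack{w\le N^k\\ w\text{ powerful}}}\ \sum_{w_1\cdots w_k=w}A_{w_1}\circ\dots\circ A_{w_k}\circ\sum_{\ell\le N^k/w}\tau_k(\ell)A_\ell .$$
By (S2) and (2.2), the norm is $\lessapprox\sum_w\Delta(N^k/w)$. The sum of $w^{-1/2}$ over powerful $w\le N^k$ is $O(\log 2N)$, which gives the first claim.

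Let $\mathbf 1$ be the all-ones vector. The second claim follows from the case $k=2$ and
$$\Delta(N)^2\le\sum_{K,K'}G(N)(K,K')^2=\mathbf 1^{\mathsf T}G(N)^{\circ2}\mathbf 1\le R\,\|G(N)^{\circ2}\|.\qquad\square$$

**Lemma 2.2.** *For $M,N\ge1$ we have $\Delta(N)\ll(MNZ)^\varepsilon M^{-1}\Delta(NM^2)$.*

*Proof.* We may assume $M\ge2$. The two-dimensional irreducible character $\chi$ of $S_3$ satisfies
$$\tfrac12\chi(g)^2+\tfrac12\chi(g^2)-\chi(g)=1\qquad(g\in S_3).$$
So for each prime $p$ we have, entrywise,
$$\mathbf 1=\tfrac12v_1^2+\tfrac12v_2-v_1+f_p,$$
where $f_p$ is bounded and is supported on the fields ramified at $p$. Since $A_p=P_1$ and $A_{p^2}=\frac12(P_1\circ P_1+P_2)$, Cauchy–Schwarz gives
$$\mathbf 1\mathbf 1^{\mathsf T}\preceq4\big(A_p+A_{p^2}+f_pf_p^{\mathsf T}\big).$$
Thus for $p\nmid n$,
$$A_n\preceq4\big(A_{np}+A_{np^2}+A_n\circ f_pf_p^{\mathsf T}\big).$$

Sum over $n\le N$ and $p\le M$. The omitted pairs with $p\mid n$ contribute $\preceq(\log_2N)G(N)$. Each integer arises as $np$ or $np^2$ at most $O(\log NM)$ times. The matrix $\sum_pf_pf_p^{\mathsf T}\succeq0$ has diagonal entries $O(\log2Z)$, so (S2) applies to it. We obtain
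$$\pi(M)\Delta(N)\ll\log(NMZ)\,\Delta(NM^2).\qquad\square$$

**Lemma 2.3.** *Let $C^z$ be the matrix with entries $C(K,K')^z$. For $\Re z\ge0$ and every matrix $G$, we have $\|C^z\circ G\|\ll_\varepsilon Z^{4\Re z+\varepsilon}\|G\|$.*

*Proof.* The exponent of $p$ in $C(K,K')$ depends only on $K\otimes\mathbb Q_p$ and $K'\otimes\mathbb Q_p$. It equals $2v_p(D_KD_{K'})$ unless $p$ divides both discriminants. For $\Re z=0$ we can therefore write
$$C(K,K')^z=|D_KD_{K'}|^{2z}\sum_{g\mid(D_K,D_{K'})}^{\flat}\ \prod_{p\mid g}c_p(K\otimes\mathbb Q_p,K'\otimes\mathbb Q_p),\qquad|c_p|\le2 .$$

Apply (S2) with $i=(g,(\mathcal K_p)_{p\mid g})$, where each $\mathcal K_p$ is an étale cubic $\mathbb Q_p$-algebra. Take $\alpha_i(K)$ to be $|D_K|^{2z}$ times the indicator that $g\mid D_K$ and $K\otimes\mathbb Q_p\cong\mathcal K_p$ for all $p\mid g$. Put the remaining factors, including the condition $g\mid D_{K'}$, into $\beta_i(K')$. The number of étale cubic $\mathbb Q_p$-algebras is bounded absolutely, so we may take $h\ll Z^\varepsilon$.

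This proves the lemma on $\Re z=0$. The function $z\mapsto Z^{-4z}C^z\circ G$ is bounded and holomorphic on $\Re z\ge0$. The Phragmén–Lindelöf principle gives the general case. $\square$

**Lemma 2.4.** *If $(\alpha,\beta)$ is admissible, then so is $(1,\alpha^{1/2}Z+\beta)$.*

*Proof.* For $K\neq K'$ the representation $\rho_K\otimes\rho_{K'}$ has no trivial constituent. It factors through a subgroup of $S_3\times S_3$, which is supersolvable and hence monomial. Its $L$-function $L(s)$ is therefore entire. Since $L=\zeta\,\zeta_{K\otimes K'}/(\zeta_K\zeta_{K'})$, its root number is $1$. Thus
$$L(1-s)=C(K,K')^{s-1/2}\gamma(s)L(s).$$
Here $\gamma$ depends only on the common signature. It is holomorphic for $\sigma>0$, with polynomial growth in vertical strips.

Fix $W\in C_c^\infty(0,\infty)$ with $W\ge0$ and $W\ge1$ on $[\frac12,1]$. Let $H=\sum_nW(n/N)A_n$. By Mellin inversion and the functional equation, $H$ agrees off the diagonal with
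$$H'=\frac1{2\pi i}\int_{(2)}\tilde W(1-s)N^{1-s}\gamma(s)\ C^{s-1/2}\circ\sum_mA_mm^{-s}\,ds .$$
The diagonal entries of $H$ are $\lessapprox N$, so $\|H\|\lessapprox N+\|H'\|$.

Put $N^*=Z^4/N$. Move the terms $m\le N^*$ to the line $\sigma=\frac12$, and leave the others on $\sigma=2$. Lemma 2.3, (2.2) and a dyadic decomposition in $m$ give
$$\|H'\|\lessapprox N^{1/2}\big(\alpha (N^*)^{1/2}+\beta\big)+\frac{Z^6}{N}\Big(\frac{\alpha}{N^*}+\frac{\beta}{(N^*)^{3/2}}\Big)\ll\alpha Z^2+\beta N^{1/2}.$$
Summing over $N,N/2,\dots$ yields
$$\Delta(N)\lessapprox N+\alpha Z^2+\beta N^{1/2}.$$
Finally, apply Lemma 2.2 with $M^2=\max(1,\alpha Z^2/N)$:
$$\Delta(N)\lessapprox NM+\alpha Z^2/M+\beta N^{1/2}\ll N+(\alpha^{1/2}Z+\beta)N^{1/2}.\qquad\square$$

### 2.3. Proof of Theorem 1.4

Applying Lemmas 2.4, 2.1 and 2.4 in turn gives the admissible pairs
$$(R,0)\ \to\ (1,R^{1/2}Z)\ \to\ (R^{1/2},R^{3/4}Z^{1/2})\ \to\ (1,R^{1/4}Z+R^{3/4}Z^{1/2}).$$
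Since $R\le Z$, the pair $(1,R^{1/4}Z)$ is admissible.

Let $\Lambda$ be the matrix with entries $\lambda_K(q_1)\cdots\lambda_K(q_k)$. Its rows are indexed by $K$, and its columns by $k$-tuples of squarefree integers $q_i\le Q$. By (2.1) and (S1), $\Lambda\Lambda^{\mathsf T}\preceq G(Q)^{\circ k}$. Lemma 2.1 gives
$$\|\Lambda\|^2\ll(QZ)^\varepsilon(Q^k+Q^{k/2}R^{1/4}Z).$$
The theorem follows on applying $\Lambda$ to the vector $a^{\otimes k}$. $\square$

We use the theorem in the following form. Define
$$\Theta(R,Z,Q)=\min\Big(R,\ \min_{1\le k\le7}\big(R^{1-1/k}+R^{1-3/(4k)}Z^{1/k}Q^{-1/2}\big)\Big).$$
Under the hypotheses of Theorem 1.4, Hölder's inequality and duality give
$$\sum_{q\le Q}^{\flat}\Big|\sum_{K\in\mathcal F}z_K\lambda_K(q)\Big|^2\ll(QZ)^\varepsilon\,Q\,\Theta(R,Z,Q)\sum_K|z_K|^2.\tag{2.3}$$
The entry $R$ in the minimum is the trivial bound.

## 3. Twisted Shintani zeta functions

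From now on $K$ runs over isomorphism classes of étale cubic $\mathbb Q$-algebras, unless it is said to be a field. The *type* of $K$ is
$$\Sigma=(K\otimes\mathbb R,\ K\otimes\mathbb Q_2,\ K\otimes\mathbb Q_3).$$
There are finitely many types. Let $D_K'$ be the part of $|D_K|$ prime to $6$. The ratio $D_K/D_K'$ depends only on the type.

### 3.1. Local factors

Let $V$ be the space of binary cubic forms. The Delone–Faddeev correspondence identifies cubic rings over $\mathbb Z$ or $\mathbb Z_p$ with $\mathrm{GL}_2$-orbits on $V$. It preserves discriminants and identifies automorphism groups with stabilizers [BST, §2]. For a bounded $\mathrm{GL}_2(\mathbb Z_p)$-invariant function $\varphi$ on $V(\mathbb Z_p)$, put
$$\eta(\varphi)=\sum_{\mathcal O\subset K\otimes\mathbb Q_p}\varphi(\mathcal O)\,|\mathrm{Disc}\,\mathcal O|_p^s,$$
where $\mathcal O$ runs over the $\mathbb Z_p$-orders.

Let $p\ge5$. We use the following functions on $V(\mathbb F_p)$:

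* $\lambda(f)$ is the number of zeros of $f$ in $\mathbb P^1(\mathbb F_p)$, minus $1$;
* $\kappa$ is the indicator of the scalar multiples of cubes of linear forms, including $0$;
* $\delta$ is the indicator of $\mathrm{Disc}f=0$;
* $1_0$ is the indicator of $f=0$.

Put $x=p^{-2s}$ and $u=(1-x)^{-1}(1-px^3)^{-1}$, and define
$$w^1=\eta(1),\qquad w^\lambda=\eta(\lambda),\qquad w^\kappa=x^{-1}\eta(\kappa),\qquad w^\delta=\eta(\delta).$$
Let $\mathsf e$ and $\mathsf t$ be the indicators that $p$ is unramified and totally ramified in $K$, respectively. Write $\mathsf l=\lambda_K(p)$. Clearly $\eta(1_0)=x^2w^1$ and $w^\delta=w^1-\mathsf e$.

**Lemma 3.1.** *The local factors are as follows.*

| | unramified | partially ramified | totally ramified |
|---|---|---|---|
| $w^1/u$ | $1+\mathsf lx+x^2$ | $p^{-s}(1+x)$ | $x$ |
| $w^\lambda/u$ | $\mathsf l+x+px^2$ | $p^{-s}(1+px^2)$ | $px^3$ |
| $w^\kappa/u$ | $x+px^2+\mathsf l\,px^3$ | $p^{-s}(1+px^2)$ | $1$ |

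*Moreover,*
$$|D_K|_p^s=(1-x)(w^1-xw^\lambda),\tag{3.1}$$
$$(1-\mathsf t)|D_K|_p^s=(1-x+px^3)w^1-xw^\lambda-xw^\kappa+xw^\delta.\tag{3.2}$$

*Proof.* The first row is the formula of Datskovsky and Wright [DW, Theorem 6.1],
$$\eta(1)=|D_K|_p^s\,\frac{\prod_i(1+x^{f_i})}{(1-x^2)(1-px^3)},$$
where the $f_i$ are the residue degrees above $p$.

Identity (3.1) is the discriminant-reducing identity of [BST], and we recall its proof. By [BST, §3], an order $\mathcal O$ has $1+\lambda(\mathcal O)$ suborders of index $p$. A nonmaximal order whose form is nonzero modulo $p$ has exactly one overorder of index $p$. The order $\mathbb Z_p+p\mathcal O$ has $1+\lambda(\mathcal O)$ such overorders. Counting inclusions of index $p$ in two ways gives
$$x(w^1+w^\lambda)=\big(w^1-|D_K|_p^s-x^2w^1\big)+x^2(w^1+w^\lambda).$$
This is (3.1), and it determines the second row.

We have $\kappa(\mathcal O)=1$ exactly when $\mathcal O$ is local with residue field $\mathbb F_p$. In the totally ramified case this holds for every order. Otherwise the orders with $\kappa=0$ are the maximal order and those of the form $\mathbb Z_p\times(\text{nonmaximal quadratic order})$. Hence
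$$\eta(1-\kappa)=|D_K|_p^s\Big(1+\frac{mx}{1-x}\Big),$$
where $m$ is the number of factors $\mathbb Q_p$ in $K\otimes\mathbb Q_p$. We have $m=1+\mathsf l$ in the unramified case and $m=1$ in the partially ramified case. This gives the third row.

Identity (3.2) follows by substituting each column of the table. $\square$

### 3.2. The series

Throughout, $q,r,d$ are squarefree, pairwise coprime and coprime to $6$. For $p\ge5$, let $w_p(K)$ be $w^\lambda$, $w^\kappa$, $w^\delta$ or $w^1$ according as $p\mid q$, $p\mid r$, $p\mid d$ or $p\nmid qrd$. Define
$$E_\Sigma(s;q,r,d)=\sum_{K\text{ of type }\Sigma}\frac1{|\mathrm{Aut}K|}\prod_{p\ge5}w_p(K)=\sum_{n\equiv0\ (d)}\frac{a_\Sigma(n;q,r)}{n^{s}}.$$
The coefficients $a_\Sigma(n;q,r)$ do not depend on $d$, because $w^\delta$ is $w^1$ with its constant term removed. Let $\mathbf E=(E_\Sigma)_\Sigma$, a column vector.

Let $\Phi_\Sigma$ be the indicator of the forms that are maximal at $2$ and $3$ and have the completions there prescribed by $\Sigma$. This is a congruence condition modulo a fixed power of $6$. Let
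$$\Phi=\Phi_\Sigma\prod_{p\mid q}\lambda\prod_{p\mid r}\kappa\prod_{p\mid d}\delta,$$
where each local function is evaluated on the reduction modulo $p$. Grouping rings by their algebras shows that $E_\Sigma$ equals $(r^2|D_K|/D'_K)^s$ times the Shintani zeta function
$$\xi^\pm(s,\Phi)=\sum_{\substack{f\in\mathrm{GL}_2(\mathbb Z)\backslash V(\mathbb Z)\\ \pm\mathrm{Disc}f>0}}\frac{\Phi(f)}{|\mathrm{Stab}f|}\,|\mathrm{Disc}f|^{-s},$$
with the sign prescribed by $\Sigma$. In particular, $E_\Sigma$ converges absolutely for $\sigma>1$, and $a_\Sigma(n;1,r)\ge0$.

Since $|\lambda|\le2+p\,1_0$, we also have
$$|a_\Sigma(n;q,r)|\le2^{\omega(q)}\sum_{c\mid q,\ c^4\mid n}c\;a_\Sigma(n/c^4;1,r).\tag{3.3}$$

### 3.3. Reflection

The next proposition is an identity of Ohno–Nakagawa type, in the spirit of the discriminant-reducing identities of [OD].

**Proposition 3.2.** *There is a constant matrix $\mathbf A$, independent of $s,q,r,d$, such that*
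$$\mathbf E(s;q,r,d)=\mathbf A\,\mathbf E(s;r,q,d).$$

*Proof.* For an étale quadratic algebra $F$, let $M$ be $\mathbb Z/3$ twisted by the character of $F$. Its Cartier dual $M^*$ is the module attached to the quadratic algebra $F^*$ with discriminant $-3D_F$ modulo squares.

Both globally and locally, étale cubic algebras with quadratic resolvent $F$ correspond to classes $c\in H^1(M)$ up to sign. The class $c=0$ gives $\mathbb Q\times F$. Comparing automorphism groups, we have for any finitely supported weight $W$
$$\sum_{K\text{ with resolvent }F}\frac{W(K)}{|\mathrm{Aut}K|}=\frac1{2|H^0(\mathbb Q,M)|}\sum_{c\in H^1(\mathbb Q,M)}W(K_c).$$

For an even function $W_v$ on $H^1(\mathbb Q_v,M)$, define
$$\widehat W_v(c^*)=\frac1{|H^0(\mathbb Q_v,M)|}\sum_cW_v(c)\langle c,c^*\rangle,$$
where the local Tate pairing is written with values in $\mathbb C^\times$. Suppose that $W_v$ is the indicator of the unramified classes for almost all $v$. Then
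$$\frac1{|H^0(\mathbb Q,M)|}\sum_{c\in H^1(\mathbb Q,M)}\prod_vW_v(c)=\frac1{|H^0(\mathbb Q,M^*)|}\sum_{c^*\in H^1(\mathbb Q,M^*)}\prod_v\widehat W_v(c^*).\tag{3.4}$$
When each $W_v$ is the indicator of a subgroup, this is the Greenberg–Wiles formula [NSW, Theorem 8.7.9]. The general case follows by linearity, since indicators of subgroups span the even functions on a finite $\mathbb F_3$-vector space.

We now compute the transforms at $p\ge5$. If $p$ ramifies in $F$, then it ramifies in $F^*$ and all the local groups vanish. The transform is the identity, and $w^\lambda=w^\kappa$ by the middle column of the table.

Suppose $p$ is unramified in $F$. Put $h=|H^0(\mathbb Q_p,M)|$ and $h^*=|H^0(\mathbb Q_p,M^*)|$. The group $H^1(\mathbb Q_p,M)$ has order $hh^*$. Its unramified subgroup has order $h$, and the annihilator of that subgroup is the unramified subgroup for $M^*$. As functions on $H^1(\mathbb Q_p,M)$,
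$$\mathsf t=1-\mathsf e,\qquad\mathsf l=h\,1_{c=0}-\mathsf e .$$
Hence $\widehat{\mathsf e}=\mathsf e$, $\widehat{\mathsf l}=\mathsf t$ and $\widehat{\mathsf t}=\mathsf l$. The table reads
$$\begin{aligned}w^1/u&=(1+x^2)\mathsf e+x\,\mathsf l+x\,\mathsf t,\\ w^\lambda/u&=(x+px^2)\mathsf e+\mathsf l+px^3\,\mathsf t,\\ w^\kappa/u&=(x+px^2)\mathsf e+px^3\,\mathsf l+\mathsf t .\end{aligned}$$
So the transform fixes $w^1$ and $w^\delta$, and exchanges $w^\lambda$ with $w^\kappa$.

At $v=2,3,\infty$, let $W_v$ be the indicator of the algebra prescribed by $\Sigma$. The product of these three transforms depends only on $\Sigma$ and on the type of $K_{c^*}$. This defines $\mathbf A$.

To compare the coefficients of a given $n^{-s}$, we may replace $w^1$ by its constant term $\mathsf e$ at all sufficiently large primes. Then (3.4) applies. Summing over $F$ proves the proposition, since $F\mapsto F^*$ is an involution. $\square$

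For fixed $\sigma>1$, Proposition 3.2 and (3.3) give $E_\Sigma(\sigma;1,r,1)\ll3^{\omega(r)}$. Using (3.3) again,
$$\sum_n|a_\Sigma(n;q,r)|\,n^{-\sigma}\ll_{\sigma,\varepsilon}(qr)^\varepsilon\qquad(\sigma>1).\tag{3.5}$$

### 3.4. The functional equation

For $j=1,2$ put
$$\gamma_j(s)=\pi^{-4s}\,\Gamma(s)^2\,\Gamma(s-\tfrac16)\,\Gamma(s+\tfrac16)\sin(j\pi s).$$
These functions are holomorphic for $\sigma\ge\frac12$ and vanish at $s=1$. They are $O((1+|t|)^{4\sigma-2})$ in vertical strips within this half-plane.

We quote the following theorem of Shintani [Sh], extended to congruence conditions by Datskovsky–Wright and F. Sato; see [TT2, §4] or [BTT, §2]. Let $\Phi$ be a $\mathrm{GL}_2(\mathbb Z/N)$-invariant function on $V(\mathbb Z/N)$. Then $(s-1)(s-\frac56)\xi^\pm(s,\Phi)$ is entire, with polynomial growth in vertical strips, and
$$\begin{pmatrix}\xi^+(1-s,\Phi)\\ \xi^-(1-s,\Phi)\end{pmatrix}=\frac{3^{6s-2}N^{4s}}2\begin{pmatrix}\gamma_2(s)&\gamma_1(s)\\3\gamma_1(s)&\gamma_2(s)\end{pmatrix}\begin{pmatrix}\xi^+(s,\widehat\Phi)\\ \xi^-(s,\widehat\Phi)\end{pmatrix}.\tag{3.6}$$
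Here $\widehat\Phi$ is supported on forms $g$ whose two middle coefficients are divisible by $3$. On these it is given by
$$\widehat\Phi(g)=N^{-4}\sum_{f\bmod N}\Phi(f)e^{2\pi i[g,f]/N},\qquad[g,f]=g_4f_1-\tfrac13g_3f_2+\tfrac13g_2f_3-g_1f_4 .$$

**Proposition 3.3.** *For $\sigma>1$,*
$$\mathbf E(1-s;q,r,d)=(qr)^{2s-1}\big(\gamma_1(s)\mathbf H_1(s)+\gamma_2(s)\mathbf H_2(s)\big)\sum_{d'\mid d}c_{d,d'}(s)\,\mathbf E(s;q,r,d'),$$
*where*
$$c_{d,d'}(s)=(d')^{4s-2}\prod_{p\mid d/d'}(p^{-1}-p^{4s-3}).$$
*The matrices $\mathbf H_j$ are independent of $q,r,d$. Their entries are series $\sum_y z_yy^{-s}$ over $y\in2^{\mathbb Z}3^{\mathbb Z}$, absolutely convergent for $\sigma\ge\frac12$.*

*Proof.* For $p\ge5$ we need the following known Fourier transforms on $V(\mathbb F_p)$ (compare [TT2, SST]):
$$\widehat\lambda=p^{-1}\kappa,\qquad\widehat\kappa=p^{-3}\lambda,\qquad\widehat\delta=p^{-2}\delta+p^{-1}1_0-p^{-3}.$$
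To verify them, let $\ell$ run over the $p+1$ linear forms up to scaling. Let $V_{\ell,j}$ be the space of forms divisible by $\ell^j$. It has codimension $j$, and its annihilator is $V_{\ell,4-j}$. For $j=1,2,3$, the sum $\sum_\ell1_{V_{\ell,j}}$ equals $\lambda+1$, $\delta+p1_0$ and $\kappa+p1_0$, respectively. The three formulas follow.

All our local functions are invariant under scaling by units, so $\widehat\Phi$ is the product of the local transforms. Include the factor $p^{4s}$ from (3.6) and, for $p\mid r$, the normalizing factor $p^{2(1-s)}$. Then (3.6) replaces the local factors as follows:
$$w^\lambda\mapsto p^{2s-1}w^\kappa,\qquad w^\kappa\mapsto p^{2s-1}w^\lambda,\qquad w^\delta\mapsto p^{4s-2}w^\delta+(p^{-1}-p^{4s-3})w^1 .$$

At $p=2,3$ the transform of $\Phi_\Sigma$ is a fixed bounded invariant function. Its factor $\eta$ is a power series in $p^{-s}$ depending only on $\Sigma$ and the type of $K$. It converges absolutely for $\sigma>\frac16$, since the formula for $\eta(1)$ holds at every prime.

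This proves the formula with $\mathbf E(s;r,q,d')$ on the right. Now apply Proposition 3.2. $\square$

## 4. Three estimates

We drop $\Sigma$ from the notation when it plays no role.

### 4.1. Short intervals

The following is a Landau-type upper bound; compare [BTT, §3].

**Lemma 4.1.** *Let $U,T\ge1$ and $0<Y_d\le Y$. With $\mathcal X=rU(1+Y)$,*
$$\sum_{d\sim U}\ \sum_{\substack{n\equiv0\ (d)\\|\log(n/Y_d)|\le1/T}}a(n;1,r)\lessapprox\frac YT+Y^{3/5}(rU^2)^{2/5}.$$

*Proof.* Call the left side $S(T)$. We may discard all $d$ with $Y_d<1/e$. Put
$$H(s)=\sum_{d\sim U}Y_d^s\,E(s;1,r,d).$$
By (3.5) and the divisor bound, $H(s)\lessapprox Y$ on $\sigma=1+\varepsilon$. In particular $S(T)\lessapprox Y$. We may therefore assume that $T_0=(Y/(rU^2))^{2/5}$ is at least $1$. As $S(T)$ is nonincreasing, it suffices to prove
$$S(T)\lessapprox Y/T+rU^2T^{3/2}\qquad(1\le T\le T_0).\tag{4.1}$$

The inverse Mellin transform of $e^{s^2/T^2}$ is $\frac{T}{2\sqrt\pi}\exp(-\frac14T^2\log^2y)$. By positivity of the coefficients,
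$$S(T)\ll\frac1T\Big|\int_{(1+\varepsilon)}H(s)e^{s^2/T^2}ds\Big|.$$

On $\sigma=1+\varepsilon$, Proposition 3.3 gives $H(1-s)=\sum_j\gamma_j(s)\sum_yz_{j,y}y^{-s}$, where $y$ runs over a countable set of positive reals and
$$\sum_{j,y}|z_{j,y}|y^{-\sigma}\lessapprox r\sum_{d\sim U}\sum_{d'\mid d}dd'\sum_{\Sigma'}\sum_{n\equiv0\ (d')}\frac{a_{\Sigma'}(n;1,r)}{n^{\sigma}}\lessapprox rU^2 .$$
The last step uses $\sum_{d\sim U,\ d'\mid d}dd'\ll U^2$ for each $d'$, the divisor bound, and (3.5).

Apply the maximum principle to $(s-1)(s-\frac56)e^{s^2}H(s)$ on the strip $-\varepsilon\le\sigma\le1+\varepsilon$. It shows that both residues of $H$ are $\lessapprox Y+rU^2$. We now move the integral to $\sigma=-\varepsilon$. The residues contribute $\lessapprox(Y+rU^2)/T$.

By Stirling's formula, $\gamma_1$ decays exponentially on vertical lines, and
$$\gamma_2(s)=c_\pm(\sigma)|t|^{4\sigma-2}e^{4it\log(|t|/(\pi e))}\big(1+O(|t|^{-1})\big)\qquad(t\to\pm\infty).$$
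The phase has second derivative $4/t$. The second derivative test on dyadic ranges gives, uniformly in $y>0$,
$$\frac1T\int_{\mathbb R}\gamma_j(1+\varepsilon+it)\,y^{-it}e^{(\varepsilon+it)^2/T^2}dt\ll T^{3/2+4\varepsilon}.$$
This proves (4.1). $\square$

### 4.2. Reducible algebras

Let $E^{\rm red}$ be the part of $E$ coming from the algebras $K=\mathbb Q\times F$.

**Lemma 4.2.** *The function $E^{\rm red}(s;q,r,d)$ continues to $\sigma>\frac35$, with at most a simple pole at $s=1$. For fixed $\sigma_0>\frac35$,*
$$E^{\rm red}(s;q,r,d)\ll\big(qrd(1+|t|)\big)^{1/5+\varepsilon}\qquad(\sigma\ge\sigma_0,\ |s-1|\ge\tfrac1{10}).$$

*Proof.* Write $F=\mathbb Q[z]/(z^2-am)$, where $a$ is a positive or negative divisor of $6$, and $m\ge1$ is squarefree and prime to $6$. The type depends only on $a$ and on $m\bmod24$. We have $|\mathrm{Aut}K|=2$ except when $am=1$. That single term is holomorphic and $O((qrd)^\varepsilon)$ in our region. It thus suffices to treat $\sum_m\chi(m)\prod_pw_p(K)$, for fixed $a$ and a character $\chi$ modulo $24$.

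By Lemma 3.1, there are functions $\alpha_p,\beta_p,\vartheta_p$ of $s$, independent of $m$, such that
$$w_p=\alpha_p+\beta_p\Big(\frac{am}p\Big)\quad(p\nmid m),\qquad w_p=\vartheta_p\,p^{-s}\quad(p\mid m).$$
For $\sigma\ge\frac12$ all three are $O(1)$. If $p\nmid qrd$, then $\alpha_p-1$, $\vartheta_p-1$ and $\beta_p$ are $O(p^{-2\sigma})$. Expanding the product and summing over $m$ gives
$$\sum_{(\ell,6)=1}^{\flat}\Big(\frac a\ell\Big)\prod_{p\mid\ell}\beta_p\ \prod_{p\nmid6\ell}\Big(\alpha_p+\vartheta_p\,\chi(p)\Big(\frac p\ell\Big)p^{-s}\Big).$$

The last product is $L(s,\chi(\frac\cdot\ell))$ times a function that is holomorphic and $O((\ell qrd)^\varepsilon)$ for $\sigma\ge\frac35$. In this half-plane, away from $s=1$, the convexity bound for the $L$-function is $(\ell(1+|t|))^{1/5+\varepsilon}$. The sum over $\ell$ converges because $2\sigma_0-\frac15>1$. The primes dividing $qrd$ contribute a factor $O((qrd)^{1/5+\varepsilon})$. $\square$

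### 4.3. Fields

Fix $r$ and $d$. For a cubic field $K$, let $r_K$ be the product of the primes $p\mid r$ that are totally ramified in $K$. Put $n_K=D'_K/r_K^2$. We split
$$E=E^{\rm red}+E^{\le Y}+E^{>Y},$$
where the last two sums run over the fields with $n_K\le Y$ and $n_K>Y$.

By Lemma 3.1, in all three ramification cases,
$$w^1=|D_K|_p^s\,u\,g,\qquad w^\lambda=|D_K|_p^s\,u\,(\mathsf l\,g+g'),$$
where
$$g=1+\mathsf lx+\mathsf ex^2,\qquad g'=(\mathsf e-\mathsf l^2)x+(p-\mathsf e\mathsf l)x^2.$$
Expanding over $p\mid q$ gives
$$\prod_{p\ge5}w_p(K)=n_K^{-s}\sum_{q_1q_2=q}\lambda_K(q_1)\sum_{m\ge1}\beta_K(q_2,m)m^{-2s},\tag{4.2}$$
with coefficients $\beta_K(q_2,m)$ that do not depend on $q_1$.

Majorize each Euler factor of the inner sum coefficientwise, uniformly in $K$. For $\sigma\geq\frac12$ the majorant is $O(1/p)$ at $p\mid q_2$, is $O(1)$ at $p\mid rd$, and is $1+O(p^{-2\sigma})$ elsewhere. Hence for fixed $\sigma>\frac12$,
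$$\sum_m\sup_K|\beta_K(q_2,m)|\,m^{-2\sigma}\ll(q_2rd)^\varepsilon q_2^{-1}.\tag{4.3}$$

The maximal order of $K$ contributes at least $\frac13$ to $a(n_K;1,r_K)$. So (3.5) gives
$$\sum_Kn_K^{-\sigma}\ll r^\varepsilon\qquad(\sigma>1\text{ fixed}).\tag{4.4}$$
In particular,
$$E^{>Y}(s;q,r,d)\ll(qrd)^\varepsilon\,Y^{2-\sigma}\qquad(\sigma\ge2).\tag{4.5}$$

**Lemma 4.3.** *Let $Q_1,T\ge1$, $Y>0$ and $t_0\in\mathbb R$, and fix $\sigma>\frac12$. With $\mathcal X=Q_1rd(1+Y)$,*
$$\frac1{Q_1T}\sum_{q\sim Q_1}\int_{t_0}^{t_0+T}|E^{\le Y}(s;q,r,d)|^2dt\lessapprox\Theta\Big(\frac YT+Y^{3/5}r^{2/5},\ Yr^{1/2},\ Q_1\Big).$$

*Proof.* We may assume $Y\ge1$. Write $\Theta$ for the right side. Insert (4.2), split the fields according to the value $r_K=r_1\mid r$, and apply Minkowski's inequality in $r_1$, $q_2$ and $m$. By (4.3), it suffices to show that
$$\sum_{q\le2Q_1}^{\flat}\int_{-T}^T\Big|\sum_{\substack{r_K=r_1\\ n_K\le Y}}z_K\lambda_K(q)n_K^{-\sigma-it}\Big|^2dt\lessapprox Q_1T\,\Theta\tag{4.6}$$
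for all $|z_K|\le1$. The shift by $t_0$ has been absorbed in $z_K$.

Gallagher's lemma [Ga, Theorem 1] states that
$$\int_{-T}^T\Big|\sum_nc_nn^{-it}\Big|^2dt\ll T^2\int_0^\infty\Big|\sum_{y<n\le ye^{1/T}}c_n\Big|^2\frac{dy}y .$$
Let $\mathcal F_y$ be the set of fields in (4.6) with $y<n_K\le ye^{1/T}$. Lemma 4.1, with $r_1$ in place of $r$ and $U=1$, gives
$$|\mathcal F_y|\lessapprox Y/T+Y^{3/5}r^{2/5}\le2Yr^{1/2}.$$

Next we bound the conductors. At $p\ge5$ ramification is tame, so the exponent of $p$ in $C(K,K')$ is the codimension of the inertia invariants. This is at most $2v_p(D_KD_{K'})$. At $p\mid r_1$, a generator of tame inertia has eigenvalues $e^{\pm2\pi i/3}$ in both $\rho_K$ and $\rho_{K'}$, so the exponent is $2$. The exponents at $2$ and $3$ are bounded. Therefore
$$C(K,K')\ll r_1^2n_K^2n_{K'}^2\le(Yr^{1/2})^4\qquad(K,K'\in\mathcal F_y).$$

So (2.3) applies to $\mathcal F_y$ with some $Z\lessapprox Yr^{1/2}$. The left side of (4.6) is thus
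$$\lessapprox T^2Q_1\Theta\int_0^\infty\sum_{K\in\mathcal F_y}n_K^{-2\sigma}\,\frac{dy}y\le TQ_1\Theta\sum_Kn_K^{-2\sigma},$$
and (4.4) finishes the proof. $\square$

## 5. Dyadic blocks

A *block* is a Dirichlet series
$$B(s)=\sum_n\frac{b(n)}{n^s}=\sum_{q\sim Q_1,\ r\sim Q_2,\ d\sim U}\frac{z(q,r,d)}{(qrd)^{2s}}\,E_\Sigma(s;q,r,d),$$
where $|z(q,r,d)|\le1$, the numbers $Q_1,Q_2,U\ge1$ are powers of $2$, and $Q_2\le Q_1$. We call it *simple* if $Q_2=U=1$. Only simple blocks are needed for Theorems 1.1 and 1.3. All estimates below are uniform in the block.

Put $Q=Q_1Q_2$ and $J=QU^2$. Let $\varrho_1$ and $\varrho_2$ be the residues of $B$ at $1$ and $\frac56$. Let $\varrho_0$ be the residue at $1$ of the series obtained by replacing $E$ with $E^{\rm red}$.

By (3.5) and the divisor bound for the sum over $d$,
$$\sum_n|b(n)|n^{-1-\varepsilon}\ll J^{-1}.\tag{5.1}$$
Next apply (3.3) and Lemma 4.1 for each $q$, $r$ and $c\mid q$, with $Y_d=X/((qrd)^2c^4)$. With $\mathcal X=J(1+X)$, and using $Q_2^2\le Q$, we get
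$$\sum_{|\log(n/X)|\le1/T}|b(n)|\lessapprox Q\Big(\frac X{Q^2U^2T}+\Big(\frac X{Q^2U^2}\Big)^{3/5}(Q_2U^2)^{2/5}\Big)\le\frac X{JT}+X^{3/5}.\tag{5.2}$$

### 5.1. Smoothed sums

A *kernel of height* $T\ge1$ is an entire function $h$ such that, for every $A$ and every vertical strip,
$$h(s)\ll T^{-1}(1+|t|/T)^{-A}.$$
Our estimates depend on $h$ only through these implied constants. Put
$$I(X,h)=\frac1{2\pi i}\int_{(2)}B(s)X^sh(s)\,ds,$$
and define
$$P=JT,\qquad Y=\frac1{U^2}\min\Big(\frac X{Q^2},\frac{P^4}X\Big),\qquad\Theta=\Theta\Big(\frac YT+Y^{3/5}Q_2^{2/5},\ YQ_2^{1/2},\ Q_1\Big),$$
$$\mathcal E=X^{1/2}\big(\Theta^{1/2}+Y^{1/10}P^{1/5}\big).$$

**Proposition 5.1.** *Let $h$ be a kernel of height $T$, and suppose $P\le X$.*

1. *If $X\le QP^2$, then $I(X,h)=\varrho_0h(1)X+O(X^\varepsilon\mathcal E)$.*
2. *If $X\ge QP^2$, then $I(X,h)=\varrho_1h(1)X+\varrho_2h(\frac56)X^{5/6}+O(X^\varepsilon\mathcal E)$.*

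*Proof.* Here $\mathcal X=X$. In case 1 we have $Y=X/(QU)^2$, and we insert the definition of $B$.

In case 2 we have $Y=Q^4U^6T^4/X$. We move the contour to $\sigma=-1$, which produces the two stated main terms. We then replace $s$ by $1-s$ and apply Proposition 3.3.

In either case, what remains is a sum over $r\sim Q_2$, $d\sim U$, and $\lessapprox1$ pairs $(d',\Sigma')$ with $d'\mid d$, of expressions
$$\sum_{q\sim Q_1}\frac1{2\pi i}\int_{(2)}m_q(s)E_{\Sigma'}(s;q,r,d')\,ds .$$
The functions $m_q$ are holomorphic for $\sigma\ge\frac12$. In vertical strips within this half-plane, they satisfy
$$m_q(s)\lessapprox\frac{X^{1/2}}{QU}\,Y^{\sigma-1/2}\,T^{-1}(1+|t|/T)^{-A}\tag{5.3}$$
for every $A$. In case 1 this is immediate. In case 2 we have $c_{d,d'}(s)\lessapprox U^{4\sigma-2}$, and (5.3) follows from
$$X^{1-\sigma}(QU)^{2\sigma-2}\cdot Q^{2\sigma-1}\cdot T^{4\sigma-2}\cdot U^{4\sigma-2}=\frac{X^{1/2}}{QU}Y^{\sigma-1/2}.$$
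In case 2 we also have $m_q(1)=0$, because $\gamma_j(1)=0$.

Put $Y'=X^\varepsilon Y$ and split $E=E^{\rm red}+E^{\le Y'}+E^{>Y'}$.

* For $E^{>Y'}$, move the contour far to the right. By (4.5) and (5.3), the contribution is $\lessapprox X^{1/2}Y^{3/2}X^{\varepsilon(2-\sigma)}$. This is $O(\mathcal E)$ for large fixed $\sigma$, as $Y\le X$.
* For $E^{\le Y'}$, move to $\sigma=\frac12+\varepsilon$ and cut the line into segments of length $T$. By (5.3), Cauchy–Schwarz and Lemma 4.3, the contribution is $\lessapprox X^{1/2}\Theta^{1/2}$.
* For $E^{\rm red}$, move to $\sigma=\frac35+\varepsilon$. The pole at $1$ contributes $\varrho_0h(1)X$ in case 1 and nothing in case 2. By Lemma 4.2, the new integral contributes $\lessapprox X^{1/2}Y^{1/10}(QUT)^{1/5}$, and $QUT\le P$. $\square$

### 5.2. The exponents

**Lemma 5.2.** *Suppose $P\le X^{1-\theta}$. Then $\mathcal E\ll X^\theta$ in each of the following cases:*

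* **(A)** *the block is simple and $\theta=7/11$;*
* **(B)** *the block is arbitrary and $\theta=71/109$;*
* **(C)** *the block is simple, $T=1$ and $\theta=29/48$.*

*Proof.* Put $\nu=1-\theta$, $R_1=Y/T$ and $R_2=Y^{3/5}Q_2^{2/5}$. The minimum defining $Y$ is at most the geometric mean of its two entries, so $Y\le P^2/(QU^2)=PT$. Hence
$$R_1\le P\le X^\nu,\qquad \frac{R_1}Q\le\frac{P^3}X\le X^{3\nu-1},\qquad Y\le X^{4\nu-1},\qquad YQ^2\le X.$$

In cases (A) and (B) we have $\nu<3/8$, so
$$X^{1/2}Y^{1/10}P^{1/5}\le X^{(2+3\nu)/5}\le X^{\theta}.$$
It remains to show that $\Theta\ll X^{1-2\nu}$. If $R_1\le R_2$ we use $\Theta\le2R_2$. Otherwise the first argument of $\Theta$ is at most $2R_1$, and we choose a value of $k$.

*Case (A).* Here $\nu=4/11$ and $1-2\nu=3/11$. We have $R_2=Y^{3/5}\le X^{3/11}$. With $k=4$, the two terms are $R_1^{3/4}\le X^{3/11}$ and
$$R_1^{13/16}Y^{1/4}Q^{-1/2}=R_1^{5/16}(R_1/Q)^{1/2}Y^{1/4}\le X^{(5+2+5)/44}=X^{3/11}.$$

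*Case (B).* Here $\nu=38/109$ and $1-2\nu=33/109$. Recall that $Q_2\le Q^{1/2}\le Q_1$. We have
$$R_2\le Y^{1/2}(YQ^2)^{1/10}\le X^{43/218+1/10}\le X^{33/109}.$$
With $k=7$, the two terms are $R_1^{6/7}\le X^{33/109}$ and
$$R_1^{25/28}Y^{1/7}Q_2^{1/14}Q_1^{-1/2}\le\big(R_1^{19}(R_1/Q)^6Y^4\big)^{1/28}\le X^{33/109},$$
because $19\cdot38+6\cdot5+4\cdot43=28\cdot33$.

*Case (C).* Here $P=Q$ and $Y=\min(X/Q^2,Q^4/X)\le\min(Q,X^{1/3})$. If $Y<1$ then $\Theta\le2$. Otherwise $k=2$ gives
$$\Theta\ll Y^{1/2}+Y^{9/8}Q^{-1/2}\ll Y^{5/8}\le X^{5/24}.$$
Also $Y^{1/10}P^{1/5}\le X^{1/10}$. Hence $\mathcal E\ll X^{29/48}+X^{3/5}\ll X^{29/48}$. $\square$

### 5.3. The asymptotic formula for a block

**Proposition 5.3.** *Let $\theta=7/11$ for simple blocks and $\theta=71/109$ in general. Then $\varrho_1,\varrho_2\ll J^{-1/10}$. For all $X>0$ and all small $\varepsilon>0$,*
$$\sum_{n\le X}b(n)=\varrho_1X+\tfrac65\varrho_2X^{5/6}+O(X^{\theta+2\varepsilon}J^{-\varepsilon}).\tag{5.4}$$
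*For simple blocks and $\psi\in C_c^\infty(0,\infty)$ we also have*
$$\sum_nb(n)\psi(n/X)=\varrho_1\tilde\psi(1)X+\varrho_2\tilde\psi(\tfrac56)X^{5/6}+O(X^{29/48+2\varepsilon}J^{-\varepsilon}).\tag{5.5}$$

*Proof.* In Steps 1 and 2, $\theta$ may be the exponent from any of the cases (A), (B), (C). Put $X_1=J^{1/(1-\theta)}\ge J$.

**Step 1: kernels of height 1.** We claim that for such a kernel and $X\ge X_1$,
$$I(X,h)=\varrho_1h(1)X+\varrho_2h(\tfrac56)X^{5/6}+O(X^{\theta+\varepsilon}).\tag{5.6}$$
Let $X_0=QJ^2$. If $X\ge X_0$, this follows from Proposition 5.1(2) and Lemma 5.2.

Suppose $X_1\le X<X_0$. Both parts of Proposition 5.1 apply at the point $X_0$. Compare them there for the two kernels $(s-\frac56)e^{s^2}$ and $(s-1)e^{s^2}$. This gives
$$|\varrho_1-\varrho_0|X_0+|\varrho_2|X_0^{5/6}\ll X_0^{\theta+\varepsilon}.$$
Since $\theta+\varepsilon<\frac56$, the same inequality holds with the smaller number $X$ in place of $X_0$. Proposition 5.1(1) now gives (5.6).

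**Step 2: small $X$.** By (5.1), $I(X_1,h)\ll X_1^{1+\varepsilon}/J=X_1^{\theta+\varepsilon}$. Applying (5.6) at $X_1$ to the same two kernels gives
$$|\varrho_1|X_1+|\varrho_2|X_1^{5/6}\ll X_1^{\theta+\varepsilon}.$$
This implies $\varrho_1,\varrho_2\ll J^{-1/10}$. Together with (5.1), it also shows that for $X\le X_1$ the relevant sum and both main terms in (5.4) or (5.5) are
$$\ll X_1^{\theta+\varepsilon}(X/X_1)^{5/6}\le X^{\theta+2\varepsilon}J^{-\varepsilon}.$$
For $X\ge X_1$ we have $X^{\theta+\varepsilon}\le X^{\theta+2\varepsilon}J^{-\varepsilon}$. So (5.5) follows from (5.6) in case (C), with $h=\tilde\psi$.

**Step 3: the sharp cutoff.** We are now in case (A) or (B), with $X\ge X_1$. Put
$$\phi_T(s)=\exp\big(-s^2(s-1)(s-\tfrac56)/T^4\big).$$
This function equals $1$ at $s=0,\frac56,1$. It is $O(\exp(-t^4/(2T^4)))$ when $|\sigma|\ll T$. Moving the contour to $\sigma=\pm2T$ shows that
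$$\frac1{2\pi i}\int_{(2)}y^{-s}\phi_T(s)\frac{ds}s=1_{y\le1}+O(e^{-2T|\log y|}).\tag{5.7}$$

Let $T_*\ge1$ be the power of $2$ with $\frac12X^{1-\theta}<JT_*\le X^{1-\theta}$. Apply (5.2) with $T=T_*$ at the points $Xe^{j/T_*}$, $j\in\mathbb Z$, and sum with weights $e^{-2|j|}$. This gives
$$\sum_n|b(n)|e^{-2T_*|\log(n/X)|}\ll X^{\theta+\varepsilon}.$$
The same bound holds with $X/2$ in place of $X$ on the left. With $h_0(s)=(1-2^{-s})/s$, (5.7) therefore yields
$$\sum_{X/2<n\le X}b(n)=I(X,h_0\phi_{T_*})+O(X^{\theta+\varepsilon}).$$

Now decompose
$$h_0\phi_{T_*}=h_0\phi_1+\sum_{T=2,4,\dots,T_*}h_T,\qquad h_T=h_0\cdot(\phi_T-\phi_{T/2}).$$
The function $h_0\phi_1$ is a kernel of height $1$, so (5.6) applies to it.

Each $h_T$ is a kernel of height $T$, with uniform constants. Indeed, in a fixed strip,
$$h_T\ll(1+|t|)^3/T^4\quad(|t|\le T),\qquad h_T\ll T^{-1}\exp(-t^4/(2T^4))\quad(|t|\ge T).$$
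Moreover $h_T(1)=h_T(\frac56)=0$. So Proposition 5.1 and Lemma 5.2 give $I(X,h_T)\ll X^{\theta+\varepsilon}$, whichever part of the proposition applies.

There are $O(\log 2X)$ values of $T$. After renaming $\varepsilon$, we obtain for $X\geq X_1$
$$\sum_{X/2<n\le X}b(n)=\tfrac12\varrho_1X+\tfrac65(1-2^{-5/6})\varrho_2X^{5/6}+O(X^{\theta+\varepsilon}).$$
Apply this to $X,X/2,\dots$ until the argument drops below $X_1$, and use Step 2 for the rest. This proves (5.4). $\square$

## 6. Proofs of Theorems 1.1–1.3

Multiplying (3.1) over all $p\ge5$ gives the identity of Dirichlet series
$$\sum_{K\text{ of type }\Sigma}\frac{(D'_K)^{-s}}{|\mathrm{Aut}K|}=\sum_{(\ell,6)=1}\frac{\mu(\ell)}{\ell^{2s}}\sum_q\frac{\mu(q)}{q^{2s}}E_\Sigma(s;q,1,1).\tag{6.1}$$
The inner sum is a sum of simple blocks, one for each $Q_1$.

Similarly, (3.2) gives
$$\sum_{\substack{K\text{ of type }\Sigma\\ \text{no }p\ge5\text{ totally ramified}}}\frac{(D'_K)^{-s}}{|\mathrm{Aut}K|}=\sum_\ell\frac{\mu_1(\ell)}{\ell^{2s}}\sum_{(qrd,\ell)=1}\frac{\mu(qr)}{(qrd)^{2s}}E_\Sigma(s;q,r,d),\tag{6.2}$$
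where
$$\sum_\ell\mu_1(\ell)\ell^{-2s}=\prod_{p\ge5}(1-p^{-2s}+p^{1-6s}).$$
For the terms of (6.2) with $r>q$, apply Proposition 3.2 and interchange the names of $q$ and $r$. For each $\ell$, the inner sum is then a linear combination of blocks with bounded coefficients. It has $O(1)$ blocks for each triple $(Q_1,Q_2,U)$.

Apply Proposition 5.3 with $X/\ell^2$ in place of $X$. The sum of $J^{-\varepsilon}$ over dyadic triples converges. Both series in $\ell$ converge absolutely for $\sigma>\frac12$. So the main terms and the error terms can all be summed absolutely. Rescale $X$ by $|D_K|/D_K'$, which depends only on $\Sigma$, and sum over the types of a given sign.

From (6.1) we obtain constants $\alpha^\pm,\beta^\pm$ such that
$$\sum_{0<\pm D_K\le X}\frac1{|\mathrm{Aut}K|}=\alpha^\pm X+\beta^\pm X^{5/6}+O(X^{7/11+\varepsilon}).$$
The algebras $\mathbb Q\times F$ contribute $\frac3{2\pi^2}X+O(X^{1/2})$. There are $O(X^{1/2})$ cyclic cubic fields in this range [Co], and every other cubic field has weight $1$. Hence (1.1) holds with $\theta=7/11$ and some constants in the two main terms. By [BST, TT1] these constants must be $c_1^\pm$ and $c_2^\pm$. This proves Theorem 1.1.

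The same argument with (5.5) in place of (5.4) proves Theorem 1.3. The reducible and cyclic algebras are removed by partial summation.

For Theorem 1.2, use (6.2) and sum over the types that are not totally ramified at $2$ or $3$. Remove the reducible algebras as before. This gives a two-term formula, with error $O(X^{71/109+\varepsilon})$, for the number of cubic fields that are nowhere totally ramified. These are exactly the cubic fields with fundamental discriminant. By class field theory, there are
$$\tfrac12\big(\#\mathrm{Cl}(\mathbb Q(\sqrt D))[3]-1\big)$$
of them with discriminant $D$ [BST, §8.1]. The number of fundamental discriminants with $0<\pm D\le X$ is $\frac3{\pi^2}X+O(X^{1/2})$. Theorem 1.2 follows, with the constants identified by [TT1, Theorem 1.2]. $\square$
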